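\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\X}{\mathcal X}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Rr}{\mathcal R}
\newcommand{\mU}{\mathcal U}
\newcommand{\In}{\mathbf 1}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Dis}{\mathsf D}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}
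\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\sc Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Horospherical equidistribution at the optimal scale]{Shrinking target horospherical equidistribution at the optimal scale via characteristic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how quickly a ball in $\SL(d,\ZZ)\backslash\SL(d,\RR)$, $d\geq2$, may shrink if a horosphere expanding under $\diag(e^{-t},\dots,e^{-t},e^{(d-1)t})$ is still to equidistribute on it. A comparison of volumes rules out radii much smaller than $e^{-t}$. We show that, for almost every translated horosphere and almost every center, equidistribution holds for radii $e^{-\eta t}$ with any $\eta<1$. For every translated horosphere we obtain the range $\eta<d/(d+1)$, and for the closed horosphere we obtain the full range at every center. We also prove that the generic exponent of approximation for the linear action of $\SL(d,\ZZ)$ on $(d-1)$-frames is $1/d$.

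The results are unconditional. The main tools are an essentially sharp count of the elements of $\SL(d,\ZZ)$ that almost fix a frame, carried out one characteristic polynomial at a time, and a renormalization that converts this upper bound into equidistribution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an integer $d\geq2$. Write $G:=\SL(d,\RR)$, $\Gamma:=\SL(d,\ZZ)$ and $\X:=\Gamma\backslash G$, and let $\mu$ denote both the invariant probability measure on $\X$ and the corresponding Haar measure on $G$. The subject of this paper is the smallest scale at which an expanding horosphere in $\X$ is uniformly distributed. We find the exponent of this scale for almost every translated horosphere (Theorem~\ref{thmGeneric}) and come within a factor $d/(d+1)$ of it for every one (Theorem~\ref{thmEvery}). The same method determines how well a typical $\Gamma$-orbit of frames approximates a typical frame (Theorem~\ref{thmFrames}). The place of strong spectral information about $\X$ is taken by a counting theorem for integer matrices (Theorem~\ref{thmCount}).

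\subsection{Shrinking target equidistribution and notation}

Vectors are rows, and we identify $\Gamma g$ with the lattice $\ZZ^dg$. As in \cite{Tse22}, put
\[
\Phi^t:=\begin{pmatrix}e^{-t}I_{d-1}&0\\0&e^{(d-1)t}\end{pmatrix},\qquad
n_+(\by):=\begin{pmatrix}I_{d-1}&0\\ \by&1\end{pmatrix},\qquad
n_-(\bx):=\begin{pmatrix}I_{d-1}&{}^t\bx\\0&1\end{pmatrix},
\]
and let $N^\pm$ be the groups formed by the $n_\pm$. Then
\begin{equation}\label{eqnConj}
\Phi^tn_+(\by)\Phi^{-t}=n_+(e^{dt}\by),\qquad \Phi^tn_-(\bx)\Phi^{-t}=n_-(e^{-dt}\bx).
\end{equation}
Let $L\in G$, and let $\Aa\subset\RR^{d-1}$ be a bounded set with null boundary. The set $\Gamma Ln_-(\Aa)$ is a piece of a \emph{translated horosphere}; for $L=I_d$ the horosphere is closed. \emph{Shrinking target horospherical equidistribution} (STHE) on a family of targets $\mU_t\subset\X$ is the statement
\begin{equation}\label{eqnSTHE}
\frac1{\mu(\mU_t)}\int_\Aa\In_{\mU_t}\big(Ln_-(\bx)\Phi^t\big)\dd\bx\longrightarrow\vol(\Aa)\qquad(t\to\infty).
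\end{equation}

Tseng \cite{Tse21,Tse22} introduced this notion, together with the problem of finding the critical exponent that separates slow from fast shrinking. His targets recede into the cusp, where the visits of the horosphere are indexed by Farey points and their translates.

For targets that shrink to a point, the general tool is thickening combined with exponential mixing \cite{KM96}. See \cite{Shi,DP} for later effective results, and \cite{HdS} for rational points in small balls. This method pays for a Sobolev norm of the target, and it yields \eqref{eqnSTHE} only for radii $e^{-\eta t}$ with $\eta$ small. In related problems, results at the optimal scale have been derived from temperedness \cite{GGN} or from Sarnak's density hypothesis \cite{JK}. Those arguments use averaging operators of small norm. Here the group $N^-$ is amenable, so averages over it have norm one on the functions of mean zero in $L^2(\X)$.

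\subsection{Construction of the targets}

Let $\mathfrak g$ be the Lie algebra of $G$, and let $\Dd\subset\mathfrak g$ be a bounded set of positive measure with null boundary. For a center $z\in G$ and a small radius $r>0$, our target is
\[
\mU(z,r):=\Gamma z\exp(r\Dd).
\]
Up to a negligible error as $r\to0$, this includes the balls of any Riemannian metric on $\X$.

We say that $(L,z)$ has \emph{STHE with exponent $\eta$} if \eqref{eqnSTHE} holds for $\mU_t=\mU(z,r_t)$, as $t\to\infty$ through the integers, for all $\Aa$, all $\Dd$, and all sequences $r_t\to0$ with $r_t\geq e^{-\eta t}$. The supremum $c(L,z)$ of these $\eta$ is the \emph{critical exponent}.

At time $t$ the horosphere has volume $\asymp e^{d(d-1)t}$, and it has codimension $d(d-1)$. The expected number of its sheets passing through $\mU(z,r)$ is therefore $\asymp(re^t)^{d(d-1)}$, which suggests that $c(L,z)=1$.

\subsection{Statement of main results}

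Our first result confirms this prediction generically.

\begin{theo}\label{thmGeneric}
For almost every $(L,z)\in G\times G$ we have $c(L,z)=1$. More precisely:
\begin{enumerate}
\item almost every pair $(L,z)$ has STHE with exponent $\eta$ for every $\eta<1$;
\item for every $L$, almost every $z$, every $\eta>1$ and all $\Aa,\Dd$, the set $\Gamma Ln_-(\Aa)\Phi^t$ is disjoint from $\mU(z,e^{-\eta t})$ for all large integers $t$.
\end{enumerate}
\end{theo}

If no horosphere may be discarded, we still obtain an exponent that tends to the optimal one as $d$ grows.

\begin{theo}\label{thmEvery}
For every $L\in G$ and almost every $z\in G$ we have $\frac d{d+1}\leq c(L,z)\leq1$.
\end{theo}

For the whole closed horosphere, an elementary argument reaches every center.

\begin{theo}\label{thmClosed}
Let $L=I_d$ and $\Aa=[0,1)^{d-1}$. For every $z\in G$, the limit \eqref{eqnSTHE} holds for $\mU_t=\mU(z,r_t)$, as $t\to\infty$ through the reals, whenever $r_t\to0$ and $r_te^t/t\to\infty$.
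\end{theo}

\begin{rema}
For $d\geq3$ we do not know whether the lower bound in Theorem~\ref{thmEvery} can be raised to $1$ for every $L$. Theorems~\ref{thmGeneric} and~\ref{thmEvery} say nothing about an individual center.
\end{rema}

A \emph{frame} is a real $d\times(d-1)$ matrix $\bv$ of rank $d-1$, and $\Gamma$ acts on frames by left multiplication. Let $\|\cdot\|$ be the Hilbert--Schmidt norm, let $\Vol(\bv):=\det({}^t\bv\bv)^{1/2}$, let $\omega_k$ be the volume of the unit ball of $\RR^k$, and put $Z_d:=\zeta(2)\cdots\zeta(d)$.

\begin{theo}\label{thmFrames}
For almost every pair of frames $(\bv,\bw)$ and every $\eta<1$,
\[
\#\{\gamma\in\Gamma:\|\gamma\|\leq T,\ \|\gamma\bv-\bw\|<r\}\sim\frac{\omega_{d-1}\,\omega_{d(d-1)}}{Z_d}\cdot\frac{T^{d-1}r^{d(d-1)}}{\Vol(\bv)^{d-1}\Vol(\bw)}
\]
as $T\to\infty$ and $r\to0$ with $r\geq T^{-\eta/d}$. For almost every pair, the inequality $\|\gamma\bv-\bw\|<\|\gamma\|^{-\kappa}$ has infinitely many solutions $\gamma\in\Gamma$ if $\kappa<1/d$, and finitely many if $\kappa>1/d$.
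\end{theo}

\begin{rema}
For a fixed target, the asymptotic distribution of such orbits is due to Ledrappier \cite{Led} and Nogueira \cite{Nog} when $d=2$, and to Gorodnik \cite{Gor} in general. For $d=2$, Laurent and Nogueira \cite{LN} placed the generic exponent between $1/3$ and $1/2$; see also \cite{Kel}. The general problem of such exponents is studied in \cite{GGN}. We know of no earlier determination of the exponent in Theorem~\ref{thmFrames} for $d\geq3$.
\end{rema}

Our last result is the arithmetic input. Call a lattice of rank $n$ \emph{$Q$-bounded} if its successive minima satisfy $Q^{-1}\leq\lambda_1\leq\lambda_n\leq Q$, and let $\X(Q)$ be the set of $Q$-bounded points of $\X$.

\begin{theo}\label{thmCount}
Let $0<r<1$, $T\geq r^{-d}$ and $Q\geq2$. For $g\in G$, let $\mathcal N(g)$ be the number of $\gamma\in\Gamma$ such that $Y=g^{-1}\gamma g-I_d$ has operator norm less than $T$, while the matrix of the first $d-1$ columns of $Y$ has operator norm less than $r$. Then, for every $\varepsilon>0$,
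\[
\int_{\X(Q)}\mathcal N\dd\mu\ll_{d,\varepsilon}(QT)^\varepsilon\,T^{d-1}r^{d(d-1)}.
\]
\end{theo}

\begin{rema}
Apart from the factor $(QT)^\varepsilon$, this is the order of the Haar measure of the region in which we count. At $T=r^{-d}$ it is the contribution of $\gamma=I_d$ alone.
\end{rema}

\subsection{Outline of paper}

Section~\ref{secClosed} fixes coordinates and treats $L=I_d$. It counts primitive matrices, as in Schmidt's work on sublattices \cite{Sch}, with Ekedahl's treatment of large primes \cite{Eke}.

Section~\ref{secRenorm} deduces from Theorem~\ref{thmCount} a power saving for the mean discrepancy. Passing from a count at the critical size to equidistribution just beyond it is a strategy that goes back to Sarnak and Xue \cite{SX}. We replace the missing bound on operator norms by a decomposition into scales and a commutator identity of the kind used for horocycle flows in \cite{FU}. Section~\ref{secTranslated} then proves Theorems~\ref{thmGeneric}, \ref{thmEvery} and~\ref{thmFrames}.

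Theorem~\ref{thmCount} is proved in Section~\ref{secCount}, independently of the rest. Unfolding against a cyclic vector is an idea of Jacquet and Zagier \cite{JZ}, and the relation between conjugacy classes and zeta functions of orders is studied in \cite{Yun}. Our volume estimate is a form of Harish-Chandra descent.

\section{The closed horosphere: proof of Theorem~\ref{thmClosed}}\label{secClosed}

\subsection{Coordinates}

Write $\mathfrak g=\mathfrak n^+\oplus\mathfrak m\oplus\mathfrak n^-$, where $\mathfrak n^\pm$ is the Lie algebra of $N^\pm$ and $\mathfrak m$ is the centralizer of the flow. An element $\xi\in\mathfrak m$ is determined by its upper $(d-1)\times(d-1)$ block, and this fixes a Lebesgue measure $\mathrm d\xi$. For $\xi$ in a fixed small neighborhood of $0$, and arbitrary $\by$ and $\bx$, we use the coordinates
\[
[\by,\xi,\bx]:=n_+(\by)\,e^\xi\,n_-(\bx),\qquad \mathrm d\mu=J(\xi)\dd\by\dd\xi\dd\bx,
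\]
where $J$ is smooth and positive.

Let $\bar g$ be the frame formed by the first $d-1$ columns of $g$. The map $g\mapsto\bar g$ identifies $G/N^-$ with the space of frames. By the classical formula for the covolume of $\Gamma$, the measure $\mu$ is $Z_d^{-1}$ times the product of the Lebesgue measures on frames and on the fibers. In particular $J(0)=Z_d^{-1}$. The set $\Gamma/(\Gamma\cap N^-)$ corresponds to the \emph{primitive} frames, namely the integer frames that have rank $d-1$ modulo every prime.

\subsection{Primitive frames in a cube}

\begin{lemm}\label{lemSieve}
Among the integer points of a cube of side $h$ in $[-R,R]^{d\times(d-1)}$, the proportion of primitive frames tends to $Z_d^{-1}$ as $R\to\infty$ and $h/\log R\to\infty$.
\end{lemm}

\begin{proof}
The proportion of matrices of full rank modulo $p$ is $\prod_{j=2}^d(1-p^{-j})=1-O(p^{-2})$. For fixed $P$, the Chinese remainder theorem handles the primes $p\leq P$, and the primes $P<p\leq h$ remove a proportion $O(1/P)$.

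We show by induction on $d$ that the primes $p>h$ remove a proportion $O(h^{-1}\log R)$. Let $B$ be the upper square block of the matrix. It is singular for a proportion $O(1/h)$. Otherwise only the $O(\log R)$ prime divisors of $\det B$ matter. If $B$ has rank $d-2$ modulo such a prime $p>h$, the rank of the whole matrix drops only when the last row lies in a given hyperplane modulo $p$. This happens for a proportion $O(1/h)$ of the last rows. If $B$ has smaller rank, then $d\geq3$ and the first $d-2$ columns of $B$ are dependent modulo $p$, so the inductive hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmClosed}]
For cubes $\Cc$ and $\Cc'$, consider the set of $g=[\by,\xi,\bx]$ with $z\bar g\in\bar z+r\Cc$ and $\bx\in r\Cc'$. Its measure is $Z_d^{-1}\vol(r\Cc)\vol(r\Cc')$. As $r\to0$, the set $\exp(r\Dd)$ lies between finite disjoint unions of such sets whose measures have ratio arbitrarily close to $1$. We may therefore replace it by one of them.

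The frame of $\gamma n_-(\bx)\Phi^t$ is $e^{-t}\bar\gamma$. By unfolding and \eqref{eqnConj}, the integral in \eqref{eqnSTHE} equals
\[
e^{-d(d-1)t}\vol(r\Cc')\cdot\#\{\text{primitive frames in }e^t(\bar z+r\Cc)\}.
\]
Now apply Lemma~\ref{lemSieve} with $h\asymp re^t$ and $R\asymp e^t$.
\end{proof}

\section{Renormalization: the mean discrepancy}\label{secRenorm}

\subsection{Test functions}

A \emph{profile} is a triple $(a,b,c)$ of real, smooth, compactly supported functions on $\RR^{d-1}$, $\mathfrak m$ and $\RR^{d-1}$. For $s>0$, let $a_s$, $b_s$, $c_s$ be the images of the measures $a\dd\by$, $b\dd\xi$, $c\dd\bx$ under
\[
\by\mapsto n_+(s\by),\qquad\xi\mapsto e^{s\xi},\qquad\bx\mapsto n_-(s\bx).
\]
Let $r_0\leq1$ be sufficiently small in terms of the profile. For $r\leq r_0$ and $T\geq1$, the measure $f_{r,T}:=a_r*b_r*c_T$ has a smooth density, which we denote by the same symbol:
\begin{equation}\label{eqnDensity}
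f_{r,T}([\by,\xi,\bx])=\frac{a(\by/r)\,b(\xi/r)\,c(\bx/T)}{J(\xi)\,r^{d(d-1)}\,T^{d-1}}.
\end{equation}
In this section and the next, implied constants may depend on $d$, on the profile, and on $\eta$ and $\varepsilon$.

For $f\in L^1(G)$ define
\begin{gather*}
\Theta f(z,L):=\sum_{\gamma\in\Gamma}f(z^{-1}\gamma L),\\
\Psi(f,L):=\int_\X\Big|\Theta f(z,L)-\int f\Big|\dd\mu(z),\qquad
\Dis(f):=\int_\X\Psi(f,L)\dd\mu(L).
\end{gather*}
Both $\Psi(\cdot,L)$ and $\Dis$ are seminorms. Writing $\delta_h$ for the point mass at $h\in G$, unfolding and changing variables give
\begin{equation}\label{eqnPsi}
\Psi(f,L)\leq2\|f\|_1,\qquad\Psi(\delta_h*f*\delta_k,L)=\Psi(f,Lk^{-1}).
\end{equation}
Hence $\Dis$ is invariant under left and right translation, and $\Dis(f*\lambda)\leq\|\lambda\|\,\Dis(f)$ for every finite measure $\lambda$.

Let $\Hh_Q:=L^2(\X(Q)\times\X)$, with the unitary action $\pi$ of $G$ by right translation in the second variable. Since $\mu(\X\setminus\X(Q))\ll Q^{-d}$, we have
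\begin{equation}\label{eqnL2}
\Dis(f)\leq\Big\|\Theta f-\int f\Big\|_{\Hh_Q}+O(Q^{-d}\|f\|_1).
\end{equation}

The aim of this section is the following estimate.

\begin{prop}\label{propMain}
For every $0<\eta<1$ there is $\delta>0$ such that $\Dis(f_{r,T})\ll T^{-\delta}$ whenever $T^{-\eta/d}\leq r\leq r_0$.
\end{prop}

\subsection{Three lemmas}

We regard elements of $\mathfrak g$ as left-invariant vector fields. For a constant $C$ depending on the profile, $f_{r,T}$ is supported in
\[
\Ee(r,T):=\{[\by,\xi,\bx]:|\by|,|\xi|\leq Cr,\ |\bx|\leq CT\}.
\]

\begin{lemm}\label{lemDeriv}
Let $D$ be a monomial in vector fields of the form $TE$, $rH$ and $(r/T)F$, with fixed $E\in\mathfrak n^-$, $H\in\mathfrak m$ and $F\in\mathfrak n^+$. Then
\[
|Df_{r,T}|\ll r^{-d(d-1)}T^{-(d-1)}\In_{\Ee(r,T)}.
\]
\end{lemm}

\begin{proof}
For $Z\in\mathfrak g$, decompose $\Ad(n_-(\bx))Z=Z^++Z^0+Z^-$ along $\mathfrak n^+\oplus\mathfrak m\oplus\mathfrak n^-$. Under the vector field $Z$, the coordinates $\by$, $\xi$, $\bx$ move with velocities $Z^+$, $Z^0$, $Z^-$, up to linear maps that depend smoothly on $\xi$. These components are homogeneous polynomials in $\bx$. For $Z=F$ their degrees are $0,1,2$. For $Z=H$ we have $Z^+=0$, and the other degrees are $0,1$. For $Z=E$ only $Z^-$ is nonzero, and it is constant. So in the variables $(\by/r,\xi/r,\bx/T)$ the three rescaled fields have coefficients that are bounded on $\Ee(r,T)$, together with all their derivatives. Apply them to \eqref{eqnDensity}.
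\end{proof}

\begin{lemm}\label{lemSecond}
If $\rho\leq r_0$, $A=\rho^{-d}$ and $\Ee=\Ee(\rho,A)$, then $\|\Theta\In_\Ee\|_{\Hh_Q}\ll(QA)^\varepsilon$.
\end{lemm}

\begin{proof}
Unfolding gives
\[
\|\Theta\In_\Ee\|^2_{\Hh_Q}=\int_\Ee\int_{\X(Q)}\#\{\gamma:z^{-1}\gamma zg\in\Ee\}\dd\mu(z)\dd\mu(g).
\]
Write $g=pu$ with $p=n_+(\by)e^\xi$ and $u\in N^-$. If $z^{-1}\gamma zg=p'u'\in\Ee$, then
\[
(zp)^{-1}\gamma(zp)=p^{-1}p'u'u^{-1}.
\]
This matrix has norm $O(A)$, and its first $d-1$ columns are within $O(\rho)$ of those of $I_d$. So the number of $\gamma$ is at most $\mathcal N(zp)$, with parameters $(C'\rho,C'A)$ for some constant $C'\geq1$. Moreover $\Gamma zp\in\X(2Q)$ and $\mu(\Ee)\ll1$. Now apply Theorem~\ref{thmCount}.
\end{proof}

Let $E_{ij}$ denote the matrix units. For $i,j\leq d-1$, the brackets $[E_{id},E_{dj}]=E_{ij}-\delta_{ij}E_{dd}$ form a basis of $\mathfrak m$.

\begin{lemm}\label{lemComm}
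Let $E=E_{id}$, $F=E_{dj}$ and $H=[E,F]$. If $v,w$ are smooth vectors in a unitary representation $\pi$ of $G$ and $s\neq0$, then
\[
|\langle\pi(e^{sE})v,Hw\rangle|\leq\frac{\|Fv\|\,\|w\|+\|v\|\,\|Fw\|}{|s|}+|s|\,\|Ev\|\,\|w\|.
\]
\end{lemm}

\begin{proof}
We have $\Ad(e^{sE})F=F+sH-s^2\delta_{ij}E$, and so
\[
sH\pi(e^{sE})=\pi(e^{sE})F-F\pi(e^{sE})+s^2\delta_{ij}\,\pi(e^{sE})E.
\]
Apply this to $v$, pair with $w$, and use that $H$ and $F$ are skew-symmetric.
\end{proof}

\subsection{Proof of Proposition~\ref{propMain}}

We may assume that $T$ is large. Let $\delta_1>0$ be a small constant, chosen in Step~1, and put $\rho_1:=\max(r,T^{-\delta_1})$. With $\dot b_\rho:=\rho\,\partial_\rho b_\rho$, we have
\[
b_r=b_{\rho_1}-\int_r^{\rho_1}\dot b_\rho\,\frac{\mathrm d\rho}\rho.
\]
The flow commutes with $\exp\mathfrak m$. By \eqref{eqnConj}, conjugation by a suitable $\Phi^s$ therefore replaces $a_r$ and $c_T$ by $a_\rho$ and $c_{T_\rho}$, where $T_\rho:=rT/\rho$, and leaves the middle factor unchanged. As $\Dis$ is invariant under conjugation,
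\begin{equation}\label{eqnScales}
\Dis(f_{r,T})\leq\Dis(a_{\rho_1}*b_{\rho_1}*c_{T_{\rho_1}})+\int_r^{\rho_1}\Dis(a_\rho*\dot b_\rho*c_{T_\rho})\,\frac{\mathrm d\rho}\rho.
\end{equation}
For $r\leq\rho\leq1$ we have
\begin{equation}\label{eqnRoom}
T_\rho\geq rT\geq T^{1/2},\qquad T_\rho\,\rho^d\geq Tr^d\geq T^{1-\eta}.
\end{equation}
Fix $c'\in C_c^\infty(\RR^{d-1})$ with $c'\geq0$ and $\int c'=1$.

\subsubsection*{Step 1: the coarsest scale}
Let $\rho=\rho_1$, $Q=T^{\delta_1}$ and $g=a_\rho*b_\rho*c'_1$. Since $c$ is smooth, $a_\rho*b_\rho*c_{T_\rho}$ differs from $g*c_{T_\rho}$ by $O(1/T_\rho)$ in $L^1$.

We use exponential mixing \cite[\S2.4]{KM96}: there are $0<c_0<1$ and an $L^2$-Sobolev norm $\mathcal S$ of fixed order such that
\[
|\langle\pi(h)v,v\rangle|\ll\|h\|^{-c_0}\mathcal S(v)^2
\]
for all $h\in G$ and all smooth $v\in L^2(\X)$ of mean zero. For $z\in\X(Q)$, the function $v=\Theta g(z,\cdot)-\int g$ has $\mathcal S(v)\ll Q^{C_0}$ for some $C_0=C_0(d)$. Indeed, $\rho\geq1/Q$, so Lemma~\ref{lemDeriv} bounds the derivatives of $g$ by powers of $Q$, and a fixed compact set contains only $Q^{O(1)}$ elements of $z^{-1}\Gamma z$.

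Expanding the square shows that the average of $v$ against $c_{T_\rho}$ has norm $\ll Q^{C_0}T_\rho^{-c_0/2}$. By \eqref{eqnL2} and \eqref{eqnRoom}, the first term of \eqref{eqnScales} is
\[
\ll Q^{C_0}T^{-c_0/4}+Q^{-d}+T^{-1/2}.
\]
With $\delta_1=c_0/(8C_0)$ this saves a power of $T$.

\subsubsection*{Step 2: the fine scales}
Let $r\leq\rho\leq T^{-\delta_1}$, and put
\[
A:=\rho^{-d},\qquad K:=T^{\min(\delta_1,\,1-\eta)/2},\qquad Q:=T^2.
\]
Then $A\leq T$ and $\rho\leq K^{-2}$, and \eqref{eqnRoom} gives $T_\rho\geq K^2A$.

Identify $H\in\mathfrak g$ with the distribution $\frac{\mathrm d}{\mathrm ds}\delta_{\exp sH}|_{s=0}$. Differentiating $e^{\rho\xi}$ in $\rho$, and expanding $\xi$ in the basis of brackets above, we see that $\dot b_\rho$ is a sum of $(d-1)^2$ terms $\rho\,\tilde b_\rho*H$. Here $H=[E,F]$ is as in Lemma~\ref{lemComm}, and $\tilde b$ is $b$ multiplied by a linear coordinate. Each term has total variation $O(1)$, and we treat the terms one at a time.

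Let $\lambda$ be the uniform probability measure on $\{e^{sE}:0\leq s\leq KA\}$. Since $N^-$ is abelian and $c$ is smooth,
\[
\|c_{T_\rho}-c'_A*\lambda*c_{T_\rho}\|\ll KA/T_\rho\leq1/K.
\]
Conjugation by $e^{sH}$ acts linearly on $N^-$, so $H*c'_A-c'_A*H$ is a measure of total variation $O(1)$. Put $g:=a_\rho*\tilde b_\rho*c'_A$. Discarding the last factor $c_{T_\rho}$ as allowed by \eqref{eqnPsi}, we obtain
\begin{equation}\label{eqnFine}
\Dis(a_\rho*\rho\tilde b_\rho*H*c_{T_\rho})\ll\Dis(\rho\,g*H*\lambda)+1/K.
\end{equation}

Let $v_0:=\Theta g\in\Hh_Q$. Since $\rho^{d(d-1)}A^{d-1}=1$, Lemmas~\ref{lemDeriv} and~\ref{lemSecond} give $\|Dv_0\|\ll T^\varepsilon$ for every monomial $D$ of degree at most two in $AE$, $\rho H$ and $(\rho/A)F$. Apply Lemma~\ref{lemComm} to $v=\rho Hv_0$ and $w=\rho v_0$, so that $Hw=v$. For $|s|\leq KA$ it gives
\[
|\langle\pi(e^{sE})v,v\rangle|\ll T^{2\varepsilon}\Big(\frac A{|s|}+\frac{\rho|s|}A\Big)\leq T^{2\varepsilon}\Big(\frac A{|s|}+\frac1K\Big).
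\]
For $|s|\leq A$ we use the trivial bound $T^{2\varepsilon}$ instead.

The function $\rho\,g*H*\lambda$ has integral zero and bounded $L^1$ norm, and its image under $\Theta$ is $-\int\pi(u^{-1})v\dd\lambda(u)$. Hence
\[
\|\Theta(\rho\,g*H*\lambda)\|^2_{\Hh_Q}\ll T^{2\varepsilon}\,\frac{\log(2K)}K.
\]
By \eqref{eqnL2}, with $\varepsilon$ small, \eqref{eqnFine} is $O(K^{-1/3})$. The integral in \eqref{eqnScales} is therefore $O(K^{-1/3}\log T)$, and the proposition follows. \qed

\section{Translated horospheres: proofs of Theorems~\ref{thmGeneric}, \ref{thmEvery} and~\ref{thmFrames}}\label{secTranslated}

\subsection{From smooth to sharp cut-offs}

For $z,L\in G$, define a measure on $\RR^{d-1}\times\mathfrak m\times\RR^{d-1}$ by
\[
\nu(z,L,r,T):=\frac{Z_d}{r^{d(d-1)}T^{d-1}}\sum_{\gamma:\ z^{-1}\gamma L=[\by,\xi,\bx]}\delta_{(\by/r,\ \xi/r,\ \bx/T)}.
\]
Consider a sequence of quadruples $(z,L,r,T)$ with $r\to0$ and $T\to\infty$. By \eqref{eqnDensity}, the measures $\nu$ converge vaguely to Lebesgue measure as soon as $\Theta f_{r,T}(z,L)-\int f_{r,T}\to0$ for all profiles in a suitable countable set. This convergence of $\nu$ is unaffected if $r$ and $T$ are multiplied by factors bounded above and below. So it suffices to check it when $r$ and $T$ are integer powers of $e$.

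\begin{lemm}\label{lemSharp}
If $r_t\to0$ and $\nu(z,L\Phi^t,r_t,e^{dt})$ converges vaguely to Lebesgue measure, then \eqref{eqnSTHE} holds for $\mU_t=\mU(z,r_t)$ and all $\Aa$ and $\Dd$.
\end{lemm}

\begin{proof}
Write $r=r_t$ and $T=e^{dt}$. By approximation from inside and outside, we may assume that $\Aa$ is a cube, and replace $\exp(r\Dd)$ by $\{[\by,\xi,\bx]:(\by,\xi)\in r\Cc,\ \bx\in r\Cc'\}$ for cubes $\Cc$ and $\Cc'$. This set has measure $(Z_d^{-1}+o(1))\,r^{d^2-1}\vol(\Cc)\vol(\Cc')$.

If $z^{-1}\gamma L\Phi^t=[\by,\xi,\bx]$, then $z^{-1}\gamma Ln_-(\bx')\Phi^t=[\by,\xi,\bx+T\bx']$. So $\gamma$ contributes $(r/T)^{d-1}\vol(\Cc')$ to the integral in \eqref{eqnSTHE} if $(\by,\xi)\in r\Cc$ and $-\bx/T\in\Aa$, and nothing otherwise. The only exceptions have $-\bx/T$ within $O(r/T)$ of $\partial\Aa$, and they are negligible by hypothesis. Summing over $\gamma$ gives the result.
\end{proof}

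\subsection{Almost every horosphere}

\begin{proof}[Proof of Theorem~\ref{thmGeneric}]
Fix $0<\eta<1$ and a profile. The flow preserves $\mu$, so the mean of
\[
\Big|\Theta f_{r,e^{dt}}(z,L\Phi^t)-\int f_{r,e^{dt}}\Big|
\]
over $(z,L)\in\X\times\X$ is $\Dis(f_{r,e^{dt}})$. By Proposition~\ref{propMain}, these means are summable over $t\in\NN$ and the $O(t)$ powers $r$ of $e$ in $[e^{-\eta t},r_0]$. Hence, for almost every $(z,L)$, the displayed quantity tends to zero uniformly in these $r$. Taking countably many profiles and values of $\eta$, and applying Lemma~\ref{lemSharp}, proves (1).

For (2), the target $\mU(z,r)$ meets $\Gamma Ln_-(\Aa)\Phi^t$ exactly when
\[
\Gamma z\in\Gamma L\Phi^tn_-(e^{dt}\Aa)\exp(-r\Dd).
\]
This set has measure $\ll(re^t)^{d(d-1)}$, which is summable over $t$ when $r=e^{-\eta t}$ with $\eta>1$. The Borel--Cantelli lemma, applied to countably many $\eta$ and to balls $\Aa$ and $\Dd$ of integer radius, finishes the proof.
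\end{proof}

\subsection{Every horosphere}

The idea is to spend a short initial part of the time making the base point generic.

\begin{proof}[Proof of Theorem~\ref{thmEvery}]
The upper bound follows from Theorem~\ref{thmGeneric}(2). Fix $L$ and $0<\eta<d/(d+1)$, and let $T=e^{dt}$ and $e^{-\eta t}\leq r\leq r_0$. By the argument just given, it suffices to show that $\Psi(f_{r,T},L\Phi^t)\ll_Le^{-\delta't}$ for some $\delta'>0$.

Put $S:=e^{(d-\eta)t}$ and $f':=a_r*b_r*c'_S$, with $c'$ as before. Then $S\leq rT$. Also $r\geq S^{-\eta'/d}$, where $\eta'=d\eta/(d-\eta)<1$, so Proposition~\ref{propMain} gives $\Dis(f')\ll S^{-\delta}$. Since $\|f_{r,T}-f'*c_T\|_1\ll S/T$, \eqref{eqnPsi} and \eqref{eqnConj} give
\begin{equation}\label{eqnEvery}
\Psi(f_{r,T},L\Phi^t)\leq\int|c(\bx)|\,\Psi\big(f',Ln_-(-\bx)\Phi^t\big)\dd\bx+O(S/T).
\end{equation}

Let $\sigma$ be small, and let $|\by|,|\xi|\leq\sigma$. By Lemma~\ref{lemDeriv}, right translation by $n_+(\pm\by/T)$ changes $f'$ by $O(\sigma S/(rT))=O(\sigma)$ in $L^1$. Conjugation by $e^{\pm\xi}$ acts on each of the three coordinates by a linear map $I+O(\sigma)$, so it too changes $f'$ by $O(\sigma)$ in $L^1$. Therefore \eqref{eqnPsi} gives, for all $L'\in G$,
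\[
\Psi(f',L')=\Psi\big(f',L'n_+(\by/T)e^\xi\big)+O(\sigma).
\]
Insert this in \eqref{eqnEvery} and average over $\by$ and $\xi$. The points that occur are
\[
Ln_-(-\bx)\,n_+(\by)\,e^\xi\,\Phi^t.
\]
Their distribution in $\X$ has density $O_L(\sigma^{-d(d-1)})$ with respect to $\mu$. Indeed, this is true before $\Phi^t$ is applied, and $\Phi^t$ preserves $\mu$. Hence
\[
\Psi(f_{r,T},L\Phi^t)\ll_L\sigma^{-d(d-1)}S^{-\delta}+\sigma+e^{-\eta t}.
\]
Take $\sigma=S^{-\delta/d^2}$.
\end{proof}

\subsection{Frames}

\begin{proof}[Proof of Theorem~\ref{thmFrames}]
Write $\bv=\bar L$ and $\bw=\bar z$. Sum Proposition~\ref{propMain} over the powers $r,T$ of $e$ with $T^{-\eta/d}\leq r\leq r_0$. It follows that, for almost every $(z,L)$, the measure $\nu(z,L,r,T)$ converges vaguely to Lebesgue measure throughout the range of the theorem.

If $\|\gamma\bv-\bw\|<r$, then $z^{-1}\gamma L=[\by,\xi,\bx]$ with $\by,\xi=O(r)$. Up to an error $O(r^2)$, the matrix $\gamma\bv-\bw$ is then the image of $(\by,\xi)$ under a fixed volume-preserving linear map. Moreover $\gamma=z[\by,\xi,\bx]L^{-1}$, and the last row of $L^{-1}$ has length $\Vol(\bv)$. Hence
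\[
\|\gamma\|=|\bw\,{}^t\bx|\Vol(\bv)+O(1+r|\bx|).
\]
In the rescaled variables, the region in which we count thus converges to a product of two ellipsoids. Their volumes are $\omega_{d(d-1)}$ and $\omega_{d-1}\Vol(\bv)^{-(d-1)}\Vol(\bw)^{-1}$. This proves the asymptotic formula, and with it the assertion for $\kappa<1/d$.

Now fix $\bv$, a compact set $\Omega$ of frames, and a small ball $B\subset G$ about the identity. The sets $B\gamma L$ are disjoint. If $\|\gamma\|\leq T$ and $\gamma\bv\in\Omega$, then $B\gamma L$ lies in $\Omega'n_-(\{|\bx|\leq CT\})$ for a fixed compact set $\Omega'\subset G$. So there are $O(T^{d-1})$ such $\gamma$. The frames within $(T/2)^{-\kappa}$ of these $\gamma\bv$ have total measure $\ll T^{(d-1)(1-d\kappa)}$. For $\kappa>1/d$ this is summable over the powers $T$ of $2$, and the Borel--Cantelli lemma applies.
\end{proof}

\section{Characteristic polynomials: proof of Theorem~\ref{thmCount}}\label{secCount}

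We argue by induction on the dimension. Let $V$ be a Euclidean space of dimension $n\leq d$, on which linear maps act on the right. Fix $0<r<1\leq T$ and a unit vector $\ell\in V$, and put
\[
\Bb:=\{y\in V:|y|<T,\ \dist(y,\RR\ell)<r\}.
\]
Let $\Rr_V$ be the open set of endomorphisms $Y$ of $V$ that map the closed unit ball into $\Bb$. For $V=\RR^d$ and $\ell=e_d$, this is the region in Theorem~\ref{thmCount}. By rotation invariance, none of the bounds below depends on $\ell$.

We write $\chi_Y$ for the characteristic polynomial of $Y$, $\cov$ for covolume, $\mathrm d^\times$ for Haar measure on a general linear group, and $\mathrm dW$ for the invariant probability measure on a Grassmannian. The letter $C$ denotes constants depending only on $d$.

\subsection{Volumes}

Suppose that $Y\in\Rr_V$ preserves a subspace $W$. Orthogonal projections do not increase distances. So the maps induced by $Y$ on $W$ and on $V/W=W^\perp$ lie in $\Rr_W$ and $\Rr_{W^\perp}$, where these sets are defined by unit vectors parallel to the projections of $\ell$.

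\begin{lemm}\label{lemSection}
For $1\leq k<n$ we have
\[
\int_{\Gr(k,V)}\vol(\Bb\cap W)^{n-k}\dd W\ll r^{k(n-k)}\log(2T/r).
\]
\end{lemm}

\begin{proof}
With $\theta=\dist(\ell,W)$, we have $\vol(\Bb\cap W)\ll r^k\min(T/r,1/\theta)$. The set of $W$ with $\theta\leq s$ has measure $O(s^{n-k})$. Sum over dyadic values of $\theta$.
\end{proof}

We give the real monic polynomials of degree $n$ the Lebesgue measure in their coefficients.

\begin{lemm}\label{lemDensity}
The image of Lebesgue measure on $\Rr_V$ under $Y\mapsto\chi_Y$ has a density that is $\ll r^{n(n-1)/2}\log^n(2T/r)$.
\end{lemm}

\begin{proof}
The case $n=1$ is trivial. For $n=2$, take $\ell=e_2$ and $Y=(y_{ij})$, so that $|y_{11}|,|y_{21}|<r$ and $|y_{12}|<T$. For fixed $y_{11}$ and $y_{21}$, the map $(y_{12},y_{22})\mapsto\chi_Y$ has Jacobian $|y_{21}|$. Also $\chi_Y(y_{11})=-y_{12}y_{21}$, whence $|y_{21}|\geq|\chi_Y(y_{11})|/T$. The density at $\chi$ is therefore at most
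\[
2\int_{-r}^r\log^+\frac{rT}{|\chi(y)|}\dd y\ll r\log(2T/r),
\]
as one sees by factoring $\chi$ over $\mathbb C$.

Let $n\geq3$. Every $Y$ preserves some plane $W$. It is then described by its induced maps $Y_1$ on $W$ and $Y_2$ on $W^\perp$, and by its off-diagonal block $Z\in\Hom(W^\perp,W)$. Tilting $W$ by $\alpha\in\Hom(W,W^\perp)$ creates the opposite off-diagonal block $\pm(Y_1\alpha-\alpha Y_2)$. So the map $(W,Y_1,Y_2,Z)\mapsto Y$ has Jacobian proportional to the resultant $|\Res(\chi_{Y_1},\chi_{Y_2})|$.

Given $W$ and $Y_2$, each of the $n-2$ rows of $Z$ lies in a section of $\Bb$ parallel to $W$. Since $\Bb$ is convex and symmetric, this section has volume at most $\vol(\Bb\cap W)$. By Lemma~\ref{lemSection} and induction, for every Borel set $\mathcal P$ of polynomials,
\begin{multline*}
\vol\{Y\in\Rr_V:\chi_Y\in\mathcal P\}\\
\ll r^{2(n-2)+1+(n-2)(n-3)/2}\log^n(2T/r)\iint\In_{\mathcal P}(\chi_1\chi_2)\,|\Res(\chi_1,\chi_2)|\dd\chi_1\dd\chi_2.
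\end{multline*}
The exponent of $r$ is $n(n-1)/2$. The map $(\chi_1,\chi_2)\mapsto\chi_1\chi_2$ has Jacobian $|\Res(\chi_1,\chi_2)|$ and is at most $\binom n2$-to-one. So the last integral is $O(\vol\mathcal P)$.
\end{proof}

\subsection{Ideals}

For a monic $\chi\in\ZZ[X]$ of degree $n$, let $i_\chi(N)$ be the number of ideals of index $N$ in $\ZZ[X]$ that contain $\chi$. The next bound is uniform in $\chi$, which may have repeated roots. Its proof uses the normal form of Szekeres \cite{Sze}.

\begin{lemm}\label{lemIdeals}
For every $\varepsilon>0$ we have $\sum_Ni_\chi(N)N^{-1-\varepsilon}\ll_{n,\varepsilon}1$.
\end{lemm}

\begin{proof}
The function $i_\chi$ is multiplicative, so it suffices to prove that $i_\chi(p^k)\ll_n(k+1)^np^{k-1}$ for $k\geq1$. Let $\mathcal I$ be the set of ideals of index $p^k$ that contain some monic polynomial of degree $n$.

For $I\in\mathcal I$ and $0\leq j\leq n$, choose $g_j\in I$ of degree $j$ with the least positive leading coefficient $u_j$. Then $u_j\mid u_{j-1}$, $u_n=1$ and $u_0\cdots u_{n-1}=p^k$, and the $g_j$ generate $I$. There are at most $(k+1)^n$ sequences $(u_j)$. Put $q_j=u_{j-1}/u_j$. The polynomial $q_jg_j-Xg_{j-1}$ lies in $I_j:=\ZZ g_0+\dots+\ZZ g_{j-1}$, and its class modulo $q_jI_j$ determines $g_j$ modulo $I_j$. So each sequence arises from at most $\prod_jq_j^j=p^k$ ideals. Thus $|\mathcal I|\leq(k+1)^np^k$, which is enough when $p\leq n$.

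Let $p>n$. The image of $I$ in $\mathbb F_p[X]$ has a monic generator $g$ of degree between $1$ and $n$. The substitutions $X\mapsto X+j$ permute $\mathcal I$, and the $p$ translates of $g$ are distinct. So a given $g$ occurs for at most $|\mathcal I|/p$ ideals. If $\chi\in I$, then $g$ divides $\chi$ modulo $p$, which leaves at most $2^n$ choices for $g$.
\end{proof}

\subsection{A single characteristic polynomial}

Give the space $\GL(n,\ZZ)\backslash\GL(n,\RR)$ of all lattices in $V$ an invariant measure $\mathrm d\Lambda$. For $Q\geq2$, the lattices with covolume in $[Q^{-C},Q^C]$ have measure $O(\log Q)$. For a monic $\chi\in\ZZ[X]$ of degree $n$, define
\[
\mathsf A(\chi,Q):=\int_{\Lambda\ Q\text{-bounded}}\#\{Y\in\Rr_V:\Lambda Y\subset\Lambda,\ \chi_Y=\chi\}\dd\Lambda.
\]

\begin{prop}\label{propOne}
Let $Q\geq2T/r$, and write $\chi=X^{n-\nu}\chi_1$ with $\chi_1(0)\neq0$, so that $\nu$ is the number of nonzero roots. Then
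\[
\mathsf A(\chi,Q)\ll_\varepsilon Q^\varepsilon\,r^{\nu(n-\nu)+\nu(\nu-1)/2}.
\]
\end{prop}

\begin{proof}[Proof when $\nu=n$]
We first show that every $Y$ being counted has a cyclic vector. If not, some eigenvalue has a complex eigenspace of dimension at least two. Since $Y$ preserves a lattice, the same is true of each Galois conjugate $\beta$ of this eigenvalue. The eigenspace of $\beta$ then contains a nonzero vector $u$ in the complexification of $\ell^\perp$. The component of $uY=\beta u$ orthogonal to $\ell$ has length less than $r|u|$, so $|\beta|<r<1$. A nonzero algebraic integer cannot have all its conjugates in the open unit disc, and we have a contradiction.

The vectors that are not cyclic for $Y$ are thus the zeros of a nonzero polynomial of degree $n$. Choose a reduced basis $v_1,\dots,v_n$ of $\Lambda$, so that $|v_i|\ll Q$. At least half of the vectors $\sum k_iv_i$ with $|k_i|\leq CQ/|v_i|$ are cyclic, if $C$ is large. So, for a suitable $R\asymp Q$, the lattice $\Lambda$ contains $\gg R^n/\cov(\Lambda)$ cyclic vectors of length less than $R$. This gives
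\begin{equation}\label{eqnSeed}
\mathsf A(\chi,Q)\ll R^{-n}\int_{\Lambda\ Q\text{-bounded}}\cov(\Lambda)\,\#\{(Y,v):v\in\Lambda\text{ cyclic},\ |v|<R\}\dd\Lambda,
\end{equation}
where $Y$ runs over the same endomorphisms as before.

Identify $V$ with $\RR^n$. Let $\mathsf K$ be the matrix with rows $v,vY,\dots,vY^{n-1}$, and let $\mathsf C_\chi$ be the companion matrix of $\chi$. Then $v=e_1\mathsf K$, $Y=\mathsf K^{-1}\mathsf C_\chi\mathsf K$ and $\Lambda=\Lambda_0\mathsf K$, where $\Lambda_0\supset\ZZ^n$ is a lattice stable under $\mathsf C_\chi$. The index of $\ZZ^n$ in $\Lambda_0$ is $N=|\det\mathsf K|/\cov(\Lambda)\leq Q^C$.

By duality, these $\Lambda_0$ correspond to the sublattices of index $N$ in $\ZZ^n$ stable under ${}^t\mathsf C_\chi$. Under that matrix, $\ZZ^n$ is generated by $e_n$ as a $\ZZ[X]$-module, so it is isomorphic to $\ZZ[X]/(\chi)$. Hence there are $i_\chi(N)$ choices of $\Lambda_0$. For each of them, the sum over $\mathsf K$ unfolds the integral in \eqref{eqnSeed} to an integral over $\GL(n,\RR)$. We obtain
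\[
\mathsf A(\chi,Q)\ll\varrho(\chi)\sum_{N\leq Q^C}\frac{i_\chi(N)}N,\qquad
\varrho(\chi):=\frac1{\omega_nR^n}\int_{|e_1\mathsf K|<R}\In_{\Rr_V}(\mathsf K^{-1}\mathsf C_\chi\mathsf K)\,|\det\mathsf K|\dd^\times\mathsf K.
\]
The sum is $O(Q^\varepsilon)$ by Lemma~\ref{lemIdeals}.

The function $\varrho$ is defined for all real monic $\chi$. The map $(\chi,\mathsf K)\mapsto(Y,v)$ is a bijection onto the set of cyclic pairs, and
\[
\mathrm dY\dd v=|\det\mathsf K|\dd\chi\dd^\times\mathsf K.
\]
Indeed, both sides scale by $|\det g|$ under $\mathsf K\mapsto\mathsf Kg$, and at $\mathsf K=I_n$ the Jacobian matrix is triangular with diagonal entries $\pm1$. So $\varrho$ is a density for the measure in Lemma~\ref{lemDensity}, and it obeys the bound given there almost everywhere. Since $\Rr_V$ is open, Fatou's lemma shows that $\varrho$ is lower semicontinuous. The bound therefore holds everywhere, and in particular at our $\chi$.
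\end{proof}

\begin{proof}[Proof when $\nu<n$]
We use induction on $n$. The map $Y=0$ occurs only when $\nu=0$, and it contributes $O(\log Q)$. Consider the $Y$ of a given rank $k$, where $\max(\nu,1)\leq k<n$, and put $m=n-k$.

\emph{Unfolding.} Let $W=VY$ and $S=\Lambda\cap W$, and let $\Lambda'$ be the projection of $\Lambda$ to $W^\perp$. The space $W$ is spanned by the images under $Y$ of lattice vectors of length at most $Q$. So $S$ is $Q^2$-bounded, and $\Lambda'$ has covolume in $[Q^{-C},Q^C]$. We have
\[
\Lambda=\{u+u\tau+s:u\in\Lambda',\ s\in S\},\qquad\tau\in\Hom(W^\perp,W)/\Hom(\Lambda',S).
\]
By the decomposition of Haar measure relative to a maximal parabolic subgroup, summing over the primitive sublattices $S$ of rank $k$ and integrating over $\Lambda$ is the same, up to a constant, as integrating against $\mathrm dW\dd S\dd\Lambda'\dd\tau$. Here $\mathrm d\tau$ is Lebesgue measure, and is not normalized.

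The map $Y$ is determined by $Y_1=Y|_W$ and $Z=Y|_{W^\perp}\in\Hom(W^\perp,W)$. The first lies in $\Rr_W$, preserves $S$, and has characteristic polynomial $\chi/X^m$. The second satisfies three conditions:
\begin{enumerate}
\item $Z+\tau Y_1\in\Hom(\Lambda',S)$, because $Y$ preserves $\Lambda$;
\item the induced map $\bar Z:W^\perp\to W/W_1$ is onto, where $W_1=WY_1$;
\item $Z$ maps a fixed orthonormal basis of $W^\perp$ into $\Bb\cap W$.
\end{enumerate}
Let $\varphi(Z)$ be the indicator function of (3), so that $\int\varphi=\vol(\Bb\cap W)^m$. We claim that, for fixed $W$, $S$ and $Y_1$,
\begin{equation}\label{eqnExt}
\iint\#\{Z\}\dd\tau\dd\Lambda'\ll\log Q\int\varphi.
\end{equation}

\emph{Proof of the claim.} Let $\bar S$ be the lattice that is the image of $S$ in $W/W_1$, and let $j$ be its rank. Let $\bar\varphi$ be the integral of $\varphi$ along the cosets of $\Hom(W^\perp,W_1)$. The map $\tau\mapsto\tau Y_1$ is a homomorphism from the torus of all $\tau$ onto the subtorus defined by $\Hom(W^\perp,W_1)$. It therefore carries Haar measure to Haar measure, and
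\begin{equation}\label{eqnTorus}
\int\#\{Z\}\dd\tau=\cov\big(\Hom(\Lambda',\bar S)\big)\sum_{\substack{\bar Z\in\Hom(\Lambda',\bar S)\\ \bar Z\text{ of rank }j}}\bar\varphi(\bar Z).
\end{equation}
The sum is empty if $j>m$, and \eqref{eqnTorus} equals $\int\varphi$ if $j=0$.

If $1\leq j<m$, the maps $\bar Z$ are the linearly independent $j$-tuples in the dual of $\Lambda'$. We use the mean value theorem of Siegel and Rogers \cite{Rog}: for $j<m$, the mean over unimodular lattices in $\RR^m$ of the sum of a nonnegative function over linearly independent $j$-tuples is the integral of that function. So the mean of \eqref{eqnTorus} over the $\Lambda'$ of any given covolume is $\int\bar\varphi=\int\varphi$. Integration over the covolume contributes $O(\log Q)$.

If $j=m$, then $\Lambda'\bar Z$ is a sublattice of $\bar S$ of some index $N$. We have $N\leq Q^C$, because $|\det\bar Z|\ll T^m$ and $\cov(\bar S)\geq Q^{-C}$; for the latter, note that $S\cap W_1$ contains $SY_1$. The covolume in \eqref{eqnTorus} equals $(|\det\bar Z|/N)^m$. For a fixed sublattice, the sum over $\bar Z$ unfolds the integral over $\Lambda'$ to a constant multiple of
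\[
N^{-m}\int\bar\varphi(\bar Z)\,|\det\bar Z|^m\dd^\times\bar Z=N^{-m}\int\varphi.
\]
The sublattices of $\ZZ^m$, counted by index, have Dirichlet series $\zeta(s)\zeta(s-1)\cdots\zeta(s-m+1)$. So the sum of $N^{-m}$ over those of index at most $Q^C$ is $O(\log Q)$. This proves \eqref{eqnExt}.

\emph{Conclusion.} Sum \eqref{eqnExt} over $Y_1$, integrate over $S$, and then integrate over $W$ using Lemma~\ref{lemSection}. By induction, the maps of rank $k$ contribute
\[
\ll\log^2Q\cdot r^{k(n-k)}\,\mathsf A(\chi/X^m,Q^2)\ll Q^\varepsilon\,r^{k(n-k)+\nu(k-\nu)+\nu(\nu-1)/2}.
\]
Since $k\geq\nu$ and $r<1$, this is at most the required bound.
\end{proof}

\subsection{Summing over the polynomials}

\begin{proof}[Proof of Theorem~\ref{thmCount}]
We may increase $Q$ so that $Q\geq2T/r$; as $1/r\leq T$, this affects only the factor $(QT)^\varepsilon$. Each $Y=g^{-1}\gamma g-I_d$ counted by $\mathcal N(g)$ lies in $\Rr_{\RR^d}$, preserves $\ZZ^dg$, and satisfies $\det(I_d+Y)=1$. These conditions do not change when the lattice is dilated. Hence
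\[
\int_{\X(Q)}\mathcal N\dd\mu\ll\sum_\chi\mathsf A(\chi,2Q),
\]
where $\chi=X^d+c_1X^{d-1}+\dots+c_d$ runs over the characteristic polynomials that occur.

The largest singular value of $Y$ is less than $T$, and the others are less than $r$. So $|c_j|\ll Tr^{j-1}$. Suppose that $\chi$ has $\nu\geq1$ nonzero roots, so that $c_j=0$ for $j>\nu$. The condition $\det(I_d+Y)=1$ determines $c_1$ from the other coefficients. Since $Tr^{j-1}\geq Tr^d\geq1$, the number of such $\chi$ is
\[
\ll\prod_{j=2}^\nu Tr^{j-1}=T^{\nu-1}r^{\nu(\nu-1)/2}.
\]
By Proposition~\ref{propOne}, together they contribute
\[
\ll Q^\varepsilon\,T^{\nu-1}r^{\nu(d-1)}=Q^\varepsilon\,(Tr^d)^{\nu-1}r^{d-\nu}\leq Q^\varepsilon\,(Tr^d)^{d-1}.
\]
The remaining polynomial $X^d$ contributes $O(Q^\varepsilon)$. Since $(Tr^d)^{d-1}=T^{d-1}r^{d(d-1)}\geq1$, the theorem follows.
\end{proof}

\end{document}
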